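\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\def\PP{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Exc{\operatorname{Exc}}
\def\Sing{\operatorname{Sing}}
\def\ind{\operatorname{ind}}
\def\mult{\operatorname{mult}}
\def\orb{\mathrm{orb}}

\begin{document}

\title[Cusps and minimal models with small coefficients]{Cusps, minimal models with small coefficients\\ and the Lin--Zaidenberg problem}
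\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14H50; Secondary: 14E30, 14J26, 14R05}
\keywords{Cusp, plane curve, log Minimal Model Program, orbifold Euler number}

\begin{abstract}
Let $\bar E$ be an irreducible curve of geometric genus $g$ and first Betti number $2g+\beta$ on a smooth complex rational surface of Picard rank $\rho$. We prove that $\bar E$ has at most $2g+O(\sqrt{\rho+\beta})$ cusps, with explicit constants. The coefficient $2$ and the square root are both optimal. It follows that the maximal number of singular points of an irreducible plane curve with first Betti number $b$ is $b+\Theta(\sqrt b)$, asymptotically half of the bound conjectured by Lin and Zaidenberg. The proof runs the Minimal Model Program with a boundary coefficient of order $1/\sqrt{\rho+\beta}$. We also show that a cuspidal plane curve of genus one has at most nine cusps, which is sharp. For rational cuspidal curves on Hirzebruch surfaces the maximum is five or six, which disproves a conjecture of Moe.
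\end{abstract}

\maketitle

\section{Main results}

Let $\bar E$ be an irreducible curve on a smooth complex projective rational surface $S$. A \emph{cusp} of $\bar E$ is a singular point with one branch, of arbitrary type, and $\bar E$ is \emph{cuspidal} if it has no other singularities. How many singular points does the topology of $\bar E$ allow? Lin and Zaidenberg conjectured that an irreducible curve in $\C^2$ with first Betti number $b$ has at most $2b+1$ of them (see \cite{Bor}, \cite{Ore}). They proved this for $b=0$ \cite{ZL}. It is also known for annuli \cite{BZ} and for curves with one place at infinity \cite{Bor}.

For cuspidal curves of genus $g$ in $\PP^2$, Tono \cite{Ton} obtained the bound $(21g+17)/2$. Orevkov \cite{Ore} extended it to a bound for all plane curves which is linear in the Betti number. For $g=0$ Tono's bound was lowered to six by Palka \cite{Pal19}, and to the optimal value four by Koras and Palka \cite{KP}. On Hirzebruch surfaces Moe \cite{Moe} proved the bound $(21g+29)/2$, and she conjectured that rational cuspidal curves there have at most four cusps as well.

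In this article we determine the true order of growth, for arbitrary singularities and all rational surfaces. We write $g$ for the geometric genus of $\bar E$, $c$ for the number of its cusps and $\rho$ for the Picard rank of $S$. If $r_p$ is the number of branches at $p$, we put $\beta=\sum_{p\in\bar E}(r_p-1)$. Thus $b_1(\bar E)=2g+\beta$.

\begin{theorem}\label{thm:main}
For every irreducible curve on a smooth projective rational surface
$$c\leq 2g+8\sqrt{\rho+\beta}+1000.$$
\end{theorem}

So only the genus contributes linearly. For instance, a rational plane curve with $\beta$ nodes, whose other singularities are cusps of any types, has $O(\sqrt\beta)$ cusps. The shape of the bound cannot be improved.

\begin{proposition}\label{prop:sharp}\
\begin{enumerate}[(1)]
\item For every $g$ divisible by $3$ there is a cuspidal plane curve of genus $g$ with $2g+4$ cusps.
\item For every $\beta$ there is a rational plane curve whose singularities are $\beta$ nodes and more than $\sqrt{\beta/2}$ cusps. Blowing up the nodes gives a rational cuspidal curve with the same cusps on a surface with $\rho=\beta+1$.
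\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:LZ}
Let $s(b)$ be the maximal number of singular points of an irreducible curve in $\PP^2$ with first Betti number $b$. Then
$$b+\sqrt{b/2}\ <\ s(b)\ \leq\ b+8\sqrt{b+1}+1000.$$
The upper bound holds for irreducible curves in $\C^2$ too. In particular, the Lin--Zaidenberg conjecture holds for $b\geq1300$.
\end{corollary}

We have not optimized the constants. By Example \ref{ex:dual}, the constant $8$ cannot be replaced by a number smaller than $2\sqrt2$. When the Euler characteristic of $S\setminus\bar E$ is small, a variant of the method gives precise answers.

\begin{theorem}\label{thm:small}
Let $\bar E\subseteq S$ be cuspidal.
\begin{enumerate}[(1)]
\item If $S=\PP^2$ and $g=0$, then $c\leq4$.
\item If $S=\PP^2$ and $g=1$, then $c\leq 9$. The dual of a smooth cubic has $c=9$.
\item If $S$ is a Hirzebruch surface and $g=0$, then $c\leq6$. On $\F_1$ there is such a curve with $c=5$.
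\end{enumerate}
\end{theorem}

Part (1) is the theorem of Koras and Palka. We include it because it comes out of the same two lemmas. The earlier bounds in (2) and (3) were $19$ and $14$. The example in (3) disproves Moe's conjecture. We do not know whether six cusps can occur.

The idea of putting one fractional coefficient on the whole boundary before running the Minimal Model Program is due to Palka \cite{Pal19}, who used $\frac12$. The idea of treating the coefficient in the Bogomolov--Miyaoka--Yau (BMY) inequality as a free parameter is due to Langer \cite{Lan} and Miyaoka \cite{Mik}. We let this coefficient tend to zero, and we work on a minimal model which depends on it; see Remark \ref{rem:strategy}.

\section{Preliminaries}

We use the Minimal Model Program and the abundance theorem for log canonical (lc) surfaces \cite{Fuj}. In particular, a pseudo-effective log canonical divisor of an lc surface has an effective multiple. We write $K$ for the canonical divisor of the surface at hand and $e$ for the topological Euler characteristic. An \emph{$(n)$-curve} is a smooth rational curve with self-intersection $n$.

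\subsection{Curves and weak resolutions}

Let $B$ be a reduced curve on a smooth surface and let $p\in B$. We denote by $m_p$, $r_p$, $c_p$ and $\delta_p$ the multiplicity, the number of branches, the number of singular branches and the delta invariant. Clearly $c_p\leq m_p-r_p$. Also $2\delta_p=\sum m_i(m_i-1)$, where the sum runs over $p$ and the points infinitely near to it. If $\tilde e(B)$ is the Euler characteristic of the normalization, then
\begin{equation}\label{eq:adj}
B\cdot(K+B)=2\sum_p\delta_p-\tilde e(B).
\end{equation}

Let $X_0\to S$ be the \emph{minimal weak resolution} of $\bar E$, that is, the shortest sequence of blowups after which the proper transform $E$ is smooth. Let $D_0$ be the reduced total transform of $\bar E$. It is connected, and its multiplicities are at most $3$. Let $A_j$ be the last exceptional curve over the $j$-th cusp. The $A_j$ are disjoint $(-1)$-curves, and each meets $E$ at one point, with multiplicity at least $2$. Put
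$$B_0=E+A_1+\ldots+A_c .$$

\begin{lemma}\label{lem:A}
Let $\psi\colon X_0\to X$ be a birational morphism onto a smooth surface. If $A_j$ is not contracted, then $K\cdot\psi(A_j)<0$. Assume that $E$ is not contracted. Then:
\begin{enumerate}[(i)]
\item if $A_j$ is contracted, the branch of $\psi(E)$ coming from the $j$-th cusp is singular;
\item if $\psi(E)$ is smooth, then $\psi(E)\cdot(\psi_*B_0-\psi(E))\geq2c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Contracting a $(-1)$-curve does not increase the intersection of another curve with $K$. It does not decrease local intersection numbers or multiplicities of branches. A branch which meets the contracted curve with multiplicity $m$ acquires multiplicity $m$.
\end{proof}

\begin{lemma}\label{lem:RH}
Assume $c\geq2$. Let $F$ be a general fiber of a fibration over $\PP^1$, defined on $X_0$ or on its blowup at a point off $B_0$. If $F\cdot E>0$ or $F\cong\PP^1$, then $c\leq2g-2+2F\cdot B_0$.
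\end{lemma}

\begin{proof}
Put $\sigma=F\cdot E$. At most $F\cdot B_0-\sigma$ of the $A_j$ are horizontal. If $\sigma>0$, then each vertical $A_j$ gives a ramification point of $E\to\PP^1$, and there are at most $2g-2+2\sigma$ such points. If $\sigma=0$, then all $A_j$ are horizontal, because fibers of $\PP^1$-fibrations have normal crossings. In that case $2\leq c\leq F\cdot B_0$.
\end{proof}

\begin{lemma}\label{lem:mfs}
Assume $c\geq2$. Let $\theta\in(0,\frac12]$ be rational, and assume that $K+\theta B_0$ is not pseudo-effective. Then one of the following holds.
\begin{enumerate}[(a)]
\item $X_0$ has a $\PP^1$-fibration with $F\cdot B_0<2/\theta$.
\item There is a birational morphism $\psi\colon X_0\to\PP^2$ with $\deg\psi_*B_0<3/\theta$. It contracts $E$ only if $2c-1<1/\theta$.
\end{enumerate}
In both cases $c<2g-2+6/\theta$.
\end{lemma}

\begin{proof}
The pair $(X_0,\theta B_0)$ is canonical, and we run the Minimal Model Program for it. Suppose that the current surface is smooth, and let $B$ be the image of $B_0$. Let $A$ be a curve with $(K+\theta B)\cdot A<0$ and $K\cdot A\geq0$. Then $A$ is a component of $B$, so it is the image of $E$ by Lemma \ref{lem:A}. But the same lemma gives
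$$(K+\theta B)\cdot A=(1-\theta)K\cdot A+\theta\big(2p_a(A)-2+A\cdot(B-A)\big)\geq0 .$$
Hence only $(-1)$-curves with $B\cdot A<1/\theta$ are contracted, and the program ends with a $\PP^1$-bundle or with $\PP^2$. The claim about $E$ follows from Lemma \ref{lem:A}(ii). For the last claim apply Lemma \ref{lem:RH}, in case (b) to the lines through a general point.
\end{proof}

\subsection{Orbifold Euler numbers}

Let $Y$ be a normal projective surface and $\Delta=\sum a_i\Delta_i$ a $\Q$-divisor with $0\leq a_i\leq1$. Let $\Sigma$ be the set of singular points of $Y$ and of the support of $\Delta$. Langer \cite{Lan} defines local analytic invariants $e_x=e_x(Y,\Delta)$ and puts
$$e_{\orb}(Y,\Delta)=e\big(Y\setminus(\Sigma\cup\operatorname{Supp}\Delta)\big)+\sum_i(1-a_i)\,e(\Delta_i\setminus\Sigma)+\sum_{x\in\Sigma}e_x .$$
We need the following results of \cite{Lan}, where $(Y,\Delta)$ is lc. The numbering is that of the arXiv version.
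\begin{enumerate}[(L1)]
\item If a multiple of $K+\Delta$ is effective, then $(K+\Delta)^2\leq3e_{\orb}(Y,\Delta)$ (Theorem 0.1).
\item If $x$ is a smooth point, then $e_x\leq(1-\frac12\mult_x\Delta)^2$. If $x$ is singular but not a quotient singularity, then $e_x=0$ ((0.2.3) and (0.2.1)).
\item If $f\colon(Y',y)\to(Y,x)$ is a finite morphism of germs and $K+\Delta'=f^*(K+\Delta)$ for a boundary $\Delta'$, then $e_y=\deg f\cdot e_x$ (Theorem 1.6 and Section 3; this is the local form of Corollary 3.7).
\item If $\Delta$ consists of lines through $0\in\C^2$ with total coefficient $a$ and largest coefficient $a'\geq a/2$, then $e_0=(1-a')(1-a+a')$ (Theorem 8.3).
\end{enumerate}

\begin{lemma}\label{lem:local}\
\begin{enumerate}[(i)]
\item If $(Y,\Delta)$ is lc and a component with coefficient $1$ passes through $x$, then $e_x\leq0$.
\item For the ordinary cusp $x^2=y^3$ with coefficient $\alpha\leq\frac16$ one has $e_0=1-2\alpha$.
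\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (L2) and (L3) we may assume that $x$ is a smooth point. Since the pair is lc, a branch with coefficient $1$ is smooth, say $\{u=0\}$. The cover $u=v^N$ satisfies the assumption of (L3), and by (L2) the local number upstairs is at most $1$. So $e_x\leq1/N$ for all $N$.

(ii) Apply (L3) to the map $(x,y)\mapsto(x^2,y^3)$, with three lines of coefficients $\frac12,\frac23,\alpha$ downstairs. By (L4), $e_0=6\cdot\frac13(\frac12-\alpha)$.
\end{proof}

\section{Minimal models with small coefficients}\label{sec:model}

\begin{remark}[The strategy]\label{rem:strategy}
Consider the BMY inequality for a curve taken with a small coefficient $\alpha$. Up to the factor $3$, the genus contributes $2\alpha g$, a singular branch $-\alpha$, a rational component $-2\alpha$, and a point with several branches only $O(\alpha^2)$. If the remaining terms are bounded, we get $c-2g\leq O(1/\alpha+\alpha\beta)$, and $\alpha\approx1/\sqrt\beta$ gives the theorem.

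The remaining terms are not bounded on $S$ or on a resolution. We show that they are bounded on a model where the multiplicities are at most about $5/(2\alpha)$. There the pair need not be lc, and Section \ref{sec:bmy} deals with this. A cusp may be lost in passing to this model, but it then leaves a rational component behind. This is why the exceptional curves are kept in the boundary.
\end{remark}

\begin{notation}\label{not:const}
Fix an integer $k\geq35$ and put
$$\alpha=\frac5{2k},\qquad \theta=\frac{4k-25}{16k(k-1)},\qquad \lambda=\frac{4\theta}{k\alpha^2}.$$
Then $\alpha\leq\frac1{14}$ and $1/\theta=4k+21+\frac{525}{4k-25}$. Hence $4k<1/\theta<4k+26$ and $0<\lambda<\frac4{25}$. The number $\theta$ is chosen so that
\begin{equation}\label{eq:theta}
4\Big(\theta+\frac1k-\frac\theta k\Big)=2\alpha-\alpha^2 .
\end{equation}
\end{notation}

In this section and the next we assume that
\begin{equation}\label{eq:many}
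c>2g+24k+154 .
\end{equation}
By Lemma \ref{lem:mfs}, $K+\theta B_0$ is then pseudo-effective.

\begin{construction}
Starting with $X_0$, we contract, as long as possible, $(-1)$-curves whose intersection with the current image of $D_0$ is at most $k$. They may or may not be components of this image. Let $\psi\colon X_0\to X$ be the resulting morphism and put $B=\psi_*D_0$. Let $n$ be the number of components of $D_0-E$ which are not contracted.
\end{construction}

\begin{proposition}\label{prop:model}
The pair $(X,B)$ has the following properties.
\begin{enumerate}[(i)]
\item $B$ is connected, $\tilde e(B)=2-2g+2n$, and $m_p\leq k+1$ for all $p\in B$.
\item $\sum_{p\in B}c_p\geq c-n$.
\item At most $\rho+\beta+2n$ points of $B$ have more than one branch.
\item $(K+\theta B)\cdot(kK+B)\geq-\theta n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If the image of $E$ is a $(-1)$-curve at some stage, then by Lemma \ref{lem:A}(ii) its intersection with the image of $D_0$ is at least $2c-1>k$. So $E$ is not contracted. The other components of $B$ are rational. Each contraction produces a point of multiplicity at most $k+1$.

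(ii) At most $n$ of the $A_j$ survive, so this follows from Lemma \ref{lem:A}(i).

(iii) Call a point of $X$ \emph{marked} if a curve not contained in $D_0$ is contracted onto it. Let $n_0=\#(D_0-E)$, so that $\rho(X_0)=\rho+n_0$. The morphism $\psi$ contracts $\rho+n_0-\rho(X)$ curves, of which $n_0-n$ lie in $D_0$. Hence there are fewer than $\rho+n$ marked points.

Consider the graph whose vertices are the components of $D_0$ and its points with several branches, with one edge for each branch at such a point. Its first Betti number is $\beta$, because $D_0\to\bar E$ only contracts simply connected curves. Form the analogous graph for $B$, using only the unmarked points. The fiber of $\psi$ over an unmarked point is connected and contained in $D_0$. So the second graph arises from a subgraph of the first by contracting edges, and its first Betti number is at most $\beta$. Counting its edges and vertices gives
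$$\sum_{p\ \mathrm{unmarked}}(r_p-1)\leq n+\beta .$$

(iv) Delete from $B$, one at a time and as long as possible, $(-2)$-curves which meet the sum of the other remaining components at most once. Let $B'$ be what is left. By Lemma \ref{lem:A} no component of $\psi_*B_0$ is deleted. Therefore $K+\theta B'$ and $H=kK+B'$ are pseudo-effective. Every deleted curve $R$ satisfies $R\cdot B'\leq1$.

We claim that $H$ is nef. Suppose that $H\cdot A<0$ for an irreducible curve $A$. Then $A^2<0$. If $K\cdot A\geq0$, then $A$ is a component of $B'$ and
$$0>H\cdot A=(k-1)K\cdot A+2p_a(A)-2+A\cdot(B'-A).$$
This forces $A$ to be a $(-2)$-curve with $A\cdot(B'-A)\leq1$, which would have been deleted.

So $A$ is a $(-1)$-curve. We have $B'\cdot A\leq k-1$, while $B\cdot A\geq k+1$ by construction. Hence $A$ meets two deleted curves $R_1$ and $R_2$, or it meets one deleted curve $R_1=R_2$ at least twice. In both cases $G=2A+R_1+R_2$ is nef, $K\cdot G=-2$ and $B'\cdot G\leq2k$. Then $(K+\theta B')\cdot G\leq-2+2k\theta<0$, which contradicts pseudo-effectivity. This proves the claim.

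For a deleted curve $R$ we have $K\cdot R=0$, and $B\cdot R\geq-1$ because $B$ is connected. Thus
$$(K+\theta B)\cdot(kK+B)=(K+\theta B)\cdot H+\theta B\cdot(B-B')\geq-\theta n.\qedhere$$
\end{proof}

\section{The BMY inequality on a minimal model}\label{sec:bmy}

We keep the notation of Section \ref{sec:model}. Let $f\colon Y\to X$ be the lc modification of $(X,\alpha B)$. That is, $Y$ is the relative canonical model over $X$ of $(W,\alpha B_W+\Exc h)$, where $h\colon W\to X$ is a log resolution and $B_W$ is the proper transform of $B$. Put $\Delta=\alpha B_Y+\Exc f$. The pair $(Y,\Delta)$ is lc, $K+\Delta$ is $f$-ample, and $f$ is an isomorphism over the locus where $(X,\alpha B)$ is lc. Write
$$K_Y+\Delta=f^*(K_X+\alpha B)-\sum_pZ_p,$$
where $Z_p$ is supported over the non-lc point $p$. For $p\in\Sing B$ put
$$\phi_p=\begin{cases}3(\alpha r_p-1+e_p(X,\alpha B))&\text{if $(X,\alpha B)$ is lc at $p$,}\\ 3(\alpha r_p-1)-Z_p^2&\text{otherwise.}\end{cases}$$

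\begin{lemma}\label{lem:global}
$3e(X)-(K+\alpha B)^2-3\alpha\,\tilde e(B)+\sum_p\phi_p\geq0$.
\end{lemma}

\begin{proof}
Since $\theta m_p<1$ for all $p$, we have $K_W+\theta B_W\geq h^*(K_X+\theta B)$. As $\alpha>\theta$, it follows that $K_Y+\Delta$ is pseudo-effective, so (L1) applies. By Lemma \ref{lem:local}(i), the points of $\Exc f$ contribute at most $0$ to $e_{\orb}$. Moreover, $e(B\setminus\Sing B)=\tilde e(B)-\sum r_p$. Therefore
$$e_{\orb}(Y,\Delta)\leq e(X)-\alpha\,\tilde e(B)+\sum_{p\in\Sing B}(\alpha r_p-1)+\sum_{p\ \mathrm{lc}}e_p .$$
Finally, $(K_Y+\Delta)^2=(K_X+\alpha B)^2+\sum Z_p^2$.
\end{proof}

\begin{lemma}\label{lem:phi}
For $p\in\Sing B$ we have
$$\phi_p\leq\tfrac{42}{25}\alpha^2\delta_p-3\alpha c_p+2\alpha^2\varepsilon_p,$$
where $\varepsilon_p=1$ if $r_p>1$ and $\varepsilon_p=0$ if $r_p=1$.
\end{lemma}

\begin{proof}
Write $m=m_p$ and $r=r_p$. Assume first that the pair is lc at $p$. By (L2),
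$$\phi_p\leq-3\alpha(m-r)+\tfrac34\alpha^2m^2 .$$
We have $2\delta_p\geq m(m-1)$, and $\frac34m^2-\frac{21}{25}m(m-1)<2$ for every $m$. This settles the case $r>1$. It also settles the case $r=1$, $m\geq3$, because then $m-r\geq c_p+1$ and $3\alpha>2\alpha^2$. If $r=1$, $m=2$ and $\delta_p\geq2$, then $\frac34m^2<\frac{42}{25}\delta_p$. For an ordinary cusp, $\phi_p=-3\alpha$ by Lemma \ref{lem:local}(ii).

Assume now that the pair is not lc at $p$. We work over a neighborhood of $p$ and denote the pullback of $Z_p$ to $W$ by $Z$. Then
$$K_W+\alpha B_W+\Exc h=h^*(K+\alpha B)-Z+N,$$
where $-Z$ is $h$-nef, $N\geq0$ is exceptional over $Y$, and $N\cdot Z=0$.

Let $m_1=m,m_2,\ldots$ be the multiplicities of the proper transforms of $B$ at the centers of $h$, and put $t_i=\alpha m_i$. Then $t_1>1$, because the pair is not lc, and all $t_i\leq\frac52+\alpha$. Let $U_i$ be the total transforms on $W$ of the exceptional curves, so $U_i^2=-1$ and $U_i\cdot U_j=0$ for $i\neq j$. The proper transform of the first exceptional curve is $U=U_1-\sum_{i\geq2}\eta_iU_i$, with $\eta_i\in\{0,1\}$. Hence
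$$K_W+\alpha B_W+\tfrac34U=h^*(K+\alpha B)-(t_1-\tfrac74)U_1-\sum_{i\geq2}(t_i-1+\tfrac34\eta_i)U_i .$$
Write $x_+=\max(x,0)$ and put
$$Z'=(t_1-\tfrac74)U_1+\sum_{i\geq2}(t_i-\tfrac14)_+U_i .$$
Since $\frac34U\leq\Exc h$, the exceptional divisor $N-Z+Z'$ is effective. Intersecting it with $-Z$ gives $-Z^2\leq-Z\cdot Z'$. By the Cauchy--Schwarz inequality, $-Z^2\leq-(Z')^2$. Using the identity $3(t-1)+(t-\frac74)^2=(t-\frac14)^2$, we obtain
$$\phi_p\leq-3\alpha(m-r)+\sum_{i\geq1}(t_i-\tfrac14)_+^2 .$$

It remains to check that $(t_i-\frac14)_+^2\leq\frac{21}{25}t_i(t_i-\alpha)$, because the right hand sides add up to $\frac{42}{25}\alpha^2\delta_p$. This is clear if $t_i\leq\frac14$. On the interval $[\frac14,\frac52+\alpha]$ the difference of the two sides is a convex function of $t_i$, so it is enough to check the right endpoint. There the inequality reads $(\frac94+\alpha)^2\leq\frac{21}{10}(\frac52+\alpha)$, which holds for $\alpha\leq\frac1{14}$.
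\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the smallest integer with $k\geq35$ and $9k^2\geq\rho+\beta$. Then $24k+154\leq8\sqrt{\rho+\beta}+1000$. So it is enough to derive a contradiction from \eqref{eq:many}.

Put $q=B\cdot(K+B)$. Multiplying Proposition \ref{prop:model}(iv) by $4/k$ and using \eqref{eq:theta}, we get
$$4K^2+(2\alpha-\alpha^2)K\cdot B\geq-\lambda\alpha^2(q+n).$$
By Noether's formula $e(X)=12-K^2$. Hence
\begin{align*}
3e(X)-(K+\alpha B)^2&=36-4K^2-(2\alpha-\alpha^2)K\cdot B-\alpha^2q\\
&\leq36+\lambda\alpha^2n-(1-\lambda)\alpha^2q .
\end{align*}
Insert this into Lemma \ref{lem:global} and express $q$ by \eqref{eq:adj}. Since $2(1-\lambda)>\frac{42}{25}$, the terms $\frac{42}{25}\alpha^2\delta_p$ in Lemma \ref{lem:phi} are absorbed. By Proposition \ref{prop:model}(i)--(iii) we are left with
$$0\leq36+\lambda\alpha^2n-\big(3\alpha-(1-\lambda)\alpha^2\big)(2-2g+2n)-3\alpha(c-n)+2\alpha^2(\rho+\beta+2n).$$
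The coefficient of $n$ is at most $-3\alpha+7\alpha^2<0$, and the coefficient of $g$ is at most $6\alpha$. Therefore
$$c-2g\leq\frac{12}\alpha+\frac23\alpha(\rho+\beta)=\frac{24}5k+\frac5{3k}(\rho+\beta)<20k .$$
This contradicts \eqref{eq:many}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LZ}]
A plane curve has at most $c+\beta$ singular points, and $b=2g+\beta$. So the upper bound follows from Theorem \ref{thm:main} with $\rho=1$. Passing from an affine curve to its closure does not increase the first Betti number, which gives the affine case. The lower bound follows from Proposition \ref{prop:sharp}(2), proved in Section \ref{sec:examples}.
\end{proof}

\section{Small Euler characteristic}

In this section $\bar E$ is a singular cuspidal curve on $\PP^2$ or on a Hirzebruch surface. Then $\bar E^2>0$. Put
$$\chi=e(S\setminus\bar E)=\rho+2g,\qquad h=h^0(X_0,2K+B_0).$$
We bound $c$ when $h$ is small, and then we bound $h$ when $c$ is large. The first step is a form of classical adjunction; compare \cite{KuM}.

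\begin{lemma}\label{lem:adjunction}
If $h=0$, then $c\leq3g+4$. If $h\leq2$, then $c\leq3g+6$.
\end{lemma}

\begin{proof}
We may assume $c\geq5$. Put $p=p_a(B_0)\geq g+c$. Contract $(-1)$-curves disjoint from $B_0$ as long as possible. This does not change $h$. On the resulting surface put $L=K+B_0$.

We have $h^0(L)=p>0$, $L\cdot A_j\geq0$ and $L\cdot E\geq2c-2$. Any other curve which meets $L$ negatively would be a $(-1)$-curve disjoint from $B_0$. So $L$ is nef. Also $L\cdot B_0=2p-2$. If $L^2=0$, then $(K+\frac12B_0)\cdot L<0$, so $h=0$. If $L^2>0$, then the Kawamata--Viehweg vanishing theorem and Riemann--Roch give
$$L\cdot(2K+B_0)=2h-2,\qquad L^2=h+p-2 .$$

Assume $h\leq1$. Put $\theta=\frac12$ if $h=0$, and $\theta=\frac37$ if $h=1$. Then $(K+\theta B_0)\cdot L<0$, so Lemma \ref{lem:mfs} applies. In case (a) we have $F\cdot B_0\leq3+h$, and Lemma \ref{lem:RH} gives $c\leq2g+4+2h$.

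In case (b) the image of $B_0$ has degree $d\leq5+h$, and the image of $E$ is a curve of some degree $d'$. At most $d-d'$ of the $A_j$ survive, and each of the others gives a singular branch of the image of $E$. If $d'=1$, we get $c\leq d-1\leq4+h$. If $d'\geq2$, the net of lines has total inflection weight $3(d'+2g-2)$ on $E$, and each singular branch has weight at least $2$. Hence
$$c\leq\tfrac32(d'+2g-2)+d-d'\leq3g+\tfrac32d-3 .$$
This is at most $3g+\frac92$ for $h=0$, and at most $3g+6$ for $h=1$.

Assume $h=2$. The moving part $M$ of $|2K+B_0|$ satisfies $M\cdot L\leq2$. Since $L^2=p\geq5$, the Hodge index theorem gives $M^2=0$. So $M$ defines a fibration over $\PP^1$, whose fiber $F$ satisfies $F\cdot L\leq2$. The curve $E$ is horizontal, because $L\cdot E>2$. Finally, $F\cdot B_0=F\cdot L-F\cdot K\leq4$, so $c\leq2g+6$ by Lemma \ref{lem:RH}.
\end{proof}

For the second step we recall some terminology from \cite[Section 2]{Pal19} and \cite{Miy}. A \emph{twig} of a simple normal crossing (snc) divisor is a chain of non-branching rational components which starts at a tip. For a twig $T$, the number $d(T)$ is the determinant of minus its intersection matrix, and $\ind T=d(T-\mathrm{tip})/d(T)$. If all components of $T$ have self-intersection at most $-2$, then $\ind T\geq1/d(T)$.

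\begin{lemma}\label{lem:five-sixths}
If $h\geq1$ and $c\geq\chi+2$, then $h+g+\frac56c<3\chi+2$.
\end{lemma}

\begin{proof}
Let $(V,D)$ be the minimal log resolution of $(S,\bar E)$. The divisor $D$ is a tree. It consists of $E$ and the exceptional divisors $Q_j$ of the cusps. Each $Q_j$ contains a unique $(-1)$-curve $C_j$, which meets $E$ and two other components of $D$. The morphism $V\to X_0$ blows up only points of multiplicity at most $3$ on the reduced total transforms of $D_0$. Hence $h^0(2K+D)\geq h\geq1$. Since $D$ is big, so is $K+D$.

\smallskip
\emph{Step 1: reduction.} Contract, as long as possible, $(-1)$-curves $A$ with $A\cdot D\leq1$, and keep the notation $(V,D)$. The divisor $D$ remains a big snc tree, and $h^0(2K+D)$ does not decrease. Let $i$ be the number of contracted curves not contained in $D$. Each of them lowers $e(V\setminus D)$ by $1$. This number stays positive, by the logarithmic BMY inequality \cite[2.5]{Pal11}. So $i<\chi$ and $c-i\geq3$.

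A contracted curve not contained in $D$ meets at most one $Q_j$. A contracted component of $D$ is non-branching. It is therefore different from $E$, as long as three of the $Q_j$ are untouched, and then it is disjoint from every untouched $Q_j$. Thus at least $c-i$ of the $Q_j$ are untouched at the end. From now on $j$ runs over these.

The negative part of the Zariski decomposition of $K+D$ is now the bark of $D$, whose coefficients lie in $[0,1)$ (\cite[2.3.11]{Miy}, \cite[Section 2]{Pal19}). So $2K+D$ has no higher cohomology, by the Kawamata--Viehweg vanishing theorem. Riemann--Roch gives
\begin{equation}\label{eq:KD}
(K+D)^2=h^0(2K+D)+g-2\geq h+g-2 .
\end{equation}

\smallskip
\emph{Step 2: the coefficient $\frac12$ on $C_j$.} The exceptional curve created just before $C_j$ is a non-branching $(-2)$-curve which meets $C_j$. Let $V\to Y$ contract these curves and all maximal twigs of $D$ contained in the $Q_j$. The pair $(Y,D_Y)$, where $D_Y$ is the image of $D$, is lc. Contracting a $(-2)$-curve which is not in a twig is crepant. Hence
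$$(K_Y+D_Y)^2=(K+D)^2+\sum I_j,$$
where $I_j$ is the sum of $\ind T$ over the maximal twigs $T\subseteq Q_j$. On $Y$ put
$$u_j=(K_Y+D_Y)\cdot C_j=1-\sum_{T\text{ meets }C_j}\frac1{d(T)},\qquad v_j=-C_j^2\leq\tfrac12 .$$

Let $\Delta=D_Y-\frac12\sum C_j$. Since $\Delta\geq\frac12D_Y$, the divisor $2(K_Y+\Delta)$ is linearly equivalent to an effective one. By (L3) and (L4), the image of a twig $T$ meeting $C_j$ has local number $1/(2d(T))$. All other singular points of the pair lie on components with coefficient $1$. By Lemma \ref{lem:local}(i) we get
$$e_{\orb}(Y,\Delta)\leq\chi-i-\tfrac12\sum u_j .$$
On the other hand,
$$(K_Y+\Delta)^2=(K_Y+D_Y)^2-\sum(u_j+\tfrac14v_j).$$
So (L1) gives
\begin{equation}\label{eq:w}
(K+D)^2+\sum w_j\leq3(\chi-i),\qquad\text{where } w_j=I_j+\tfrac12u_j-\tfrac14v_j .
\end{equation}

\smallskip
\emph{Step 3: $w_j>\frac56$.} Suppose that the cusp has one Puiseux pair $(\mu,\nu)$, with $2\leq\mu<\nu$. Then $Q_j-C_j$ consists of two twigs. Their discriminants are $\nu$ and $\mu$, and their values of $\ind$ are $1-\mu/\nu$ and $\lceil\nu/\mu\rceil-\nu/\mu$. Also $v_j=1/(\mu\nu)$. Thus
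$$w_j=I_j+\frac12-\frac{2\mu+2\nu+1}{4\mu\nu}.$$
If $\nu>2\mu$, then $I_j\geq\frac12+\frac1{2\nu}+\frac1\mu$, so $w_j>1$. If $\nu=\mu+a$ with $1\leq a<\mu$, then $I_j=1-a^2/(\mu\nu)>\frac12$. In this case $w_j>\frac56$ is equivalent to
$$8\mu(\mu+a)-3(4a^2+2a+4\mu+1)>0 .$$
The left hand side increases with $\mu$, and for $\mu=a+1$ it equals $4a^2+6a-7>0$.

Suppose that the cusp has several Puiseux pairs. The two twigs at the first branching component are those of a cusp with one pair, so they contribute more than $\frac12$ to $I_j$, as we have just seen (cf.\ \cite{OZ}). The curve $C_j$ meets one further twig, of discriminant $d$, say. Hence
$$w_j>\frac12+\frac1d+\frac12\Big(1-\frac1d\Big)-\frac18>\frac56 .$$

Now \eqref{eq:KD} and \eqref{eq:w} give $h+g-2+\frac56(c-i)<3(\chi-i)$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
(1) Here $\chi=1$. If $c\geq5$, then Lemma \ref{lem:five-sixths} forces $h=0$, and Lemma \ref{lem:adjunction} gives $c\leq4$.

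(2) Here $\chi=3$. If $c\geq10$, then Lemma \ref{lem:five-sixths} forces $h\leq1$, and Lemma \ref{lem:adjunction} gives $c\leq9$. The dual of a smooth cubic has nine cusps and no other singular points.

(3) Here $\chi=2$. If $c\geq7$, then Lemma \ref{lem:five-sixths} forces $h\leq2$, and Lemma \ref{lem:adjunction} gives $c\leq6$. A curve with five cusps is given in Example \ref{ex:five}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(1) The four-cuspidal quintic (see \cite{KP}) is the closure of the affine curve $\Gamma$ parametrized by
$$t=\frac{v^3+2}{3v},\qquad z=v-\frac{v^4}4,\qquad v\in\C^* .$$
The curve $\Gamma$ has three cusps, at $v^3=1$, and they lie over the points $t^3=1$. Elsewhere $\Gamma$ is smooth and $t$ is \'etale on it. Let $P$ be a polynomial of odd degree $n$ with no critical value satisfying $t^3=1$. Put
$$\Gamma_n=\{(x,z)\in\C^2:(P(x),z)\in\Gamma\}.$$
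This curve has $3n$ cusps and no other singular points.

The function $t$ has a simple pole at $v=0$ and a double pole at $v=\infty$. Since $n$ is odd, $\Gamma_n$ has exactly one place over each of them. In particular, it is irreducible. At the first place $x$ has a simple pole and $z$ vanishes. At the second, $x$ and $z$ have poles of orders $2$ and $4n$. So in $\PP^2$ these places have different centers, a smooth point and a cusp of multiplicity $4n-2$. Thus the closure of $\Gamma_n$ is cuspidal, with $c=3n+1$. The function $x$ has degree $3$, with $3n+1$ simple ramification points. Hence $g=\frac32(n-1)$ and $c=2g+4$.

(2) For $d\geq3$ there is a rational plane curve of degree $d$ with $\lfloor\frac32(d-2)\rfloor$ ordinary cusps, whose other singular points are nodes \cite{Zar}. It has fewer than $3d$ cusps, so any of them can be deformed to nodes while the other singular points are preserved (see \cite{GS}).

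Given $\beta$, take the largest $d$ for which $c:=\binom{d-1}2-\beta$ is at most $\frac32(d-2)$. By maximality $c+d-1>\frac32(d-1)$. So $c>\frac12(d-1)>\sqrt{\beta/2}$. By the above, there is a rational curve of degree $d$ with $c$ cusps and $\beta$ nodes.
\end{proof}

\begin{example}\label{ex:dual}
The dual of a general plane curve of degree $n$ has genus $\binom{n-1}2$. Its singular points are $3n(n-2)$ cusps and $\frac12n(n-2)(n^2-9)$ nodes. Hence $c-2g=(n-2)(2n+1)$, while $\beta$ and $b_1$ are asymptotic to $n^4/2$. Together with Corollary \ref{cor:LZ} this gives
$$2\sqrt2\leq\limsup_{b\to\infty}\frac{s(b)-b}{\sqrt b}\leq8 .$$
\end{example}

\begin{example}\label{ex:five}
Consider the map $\PP^1\to\PP^2$ of degree $6$ given in affine coordinates by
$$x=\frac{t^2(1+t-3t^2)}{1+3t+3t^2},\qquad y=\frac{t^4(1-t-t^2)}{1+3t+3t^2}.$$
With $w=(1-3t^2-3t^3)/(1+3t+3t^2)^2$ we compute
$$x'=2t(1+3t)\,w,\qquad y'=4t^3(1+t)\,w .$$
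The functions $x$ and $dy/dx$ have coprime degrees $4$ and $3$. So the map is birational onto a sextic, which has five singular branches:
\begin{itemize}
\item Each of the three distinct roots of $1-3t^2-3t^3$ gives a branch with $\delta\geq1$.
\item At $t=\infty$ the branch has multiplicity $2$ and meets its tangent line with multiplicity $4$, so $\delta\geq2$.
\item At $t=0$ the function $x$ has order $2$ and $y-x^2-4x^3$ has order $8$, so $\delta\geq4$.
\end{itemize}
These branches account for at least $9$ of the arithmetic genus $10$. Two of them cannot pass through the same point, since they would meet with multiplicity at least $4$. By Theorem \ref{thm:small}(1) the sextic is not cuspidal. So it has exactly one more singular point, an ordinary node. Blowing up the node gives a rational cuspidal curve on $\F_1$ with five cusps.

The sextic itself is not new. It is the maximizing sextic with singularities $A_8+A_4+3A_2+A_1$, which appears in the classification of irreducible sextics \cite{AD}.
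\end{example}

\end{document}
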